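# Gaussian Approximation for the Planar Traveling Salesman and Matching Problems via Region-based Additivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove central limit theorems for the lengths of the shortest tour, the minimal matching and the Steiner minimal tree of $n$ independent random points in the unit square. The variances converge to positive limits that depend explicitly on the sampling density. None of these functionals is known to stabilize. We use only the fact that cutting an optimal solution along a square costs at most a multiple of the perimeter, a property we call *region-based additivity*. In the plane, this property yields a multivariate Gaussian approximation bound for general functionals of independent random fields. The proof combines the Efron–Stein inequality at many scales with an argument of Aizenman and Wehr from the theory of disordered systems.

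## 1 Introduction

The traveling salesman problem asks for the shortest closed route through a finite set of points. Its random version has been a central model of geometric probability since Beardwood, Halton and Hammersley (1959) showed that the optimal length for $n$ i.i.d. points in the square grows like a constant times $\sqrt n$. Analogous laws of large numbers hold for minimal matchings and Steiner trees (Papadimitriou, 1978; Steele, 1981a). Two lines of work bear on the fluctuations of such quantities.

- *Concentration and lower bounds.* The variance of the tour length is bounded in $n$ (Steele, 1981b), its tails are sub-Gaussian (Rhee and Talagrand, 1989), and its fluctuations do not vanish (Rhee, 1991; Chatterjee, 2019a). For planar matching, the concentration bounds known to us lose logarithmic factors (Talagrand, 1995). These results concern the size of the fluctuations and do not identify their law.
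- *Stabilization.* Gaussian limits are available when the effect of a point is determined by nearby points. This covers minimal spanning trees and many other models (Kesten and Lee, 1996; Penrose and Yukich, 2001). Stein's method supplies rates under progressively weaker hypotheses (Last, Peccati and Schulte, 2016; Chatterjee and Sen, 2017; Lachièze-Rey, Peccati and Yang, 2022; Trauthwein, 2022). Bhattacharjee and Molchanov (2022) replaced balls by general regions. Shi, Bhattacharjee, Balasubramanian and Polonik (2024) made that theory multivariate and applied it to random forests, where dependence is anisotropic and of long range.

The work of Shi et al. (2024) is our starting point, and it prompts a general question: how much locality does a Gaussian limit require? Their method needs a region that determines the contribution of each point. No useful region of this kind is known for optimal tours, since one new point might reroute the tour at any distance. The central limit theorem for tours and matchings has accordingly been a long-standing open problem; see Steele (1997), Yukich (1998) and Chatterjee and Sen (2017). We know of no earlier proof of it, or of the convergence of the variance.

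### 1.1 Contributions and the need for an analysis without stabilization

We prove both statements in the plane, for i.i.d. and for Poisson samples (Theorems 3.1 and 3.2). They follow from general results that assume no stabilization (Theorems 4.1 and 4.2).

The geometric input is classical. Rescale so that the points have unit intensity. Solving the problem separately inside and outside a square of side $r$ changes the optimal length by $O(r)$ (Karp, 1977; Redmond and Yukich, 1994). This does not directly give a limit theorem, because the optimal length inside the square also has standard deviation of order $r$.

We show that the inside of the square contributes only $o(r)$ to the fluctuations of this cutting error. The Efron–Stein bounds for the error, computed with larger and larger blocks, decrease. Hence two consecutive bounds nearly agree. At that scale the effect of a block is close to a sum of independent effects of its sub-blocks, so it is nearly Gaussian. It is also bounded by a multiple of the side of the block, and a Gaussian variable that is nearly bounded must have small variance.

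The comparison of Gaussian fluctuations with a perimeter bound is due to Imry and Ma (1975) and Aizenman and Wehr (1990). Chatterjee (2018) and Dario, Harel and Peled (2024) gave multiscale versions for spin systems, with iterated logarithms like ours. Chatterjee (2019b) proved a central limit theorem for the free energy of the random field Ising model. Our version finds the Gaussian variable through the deficit in the Efron–Stein inequality, and so needs no external field, convexity or monotonicity.

Matchings require a second idea. Inserting one point changes the parity of the sample, which has a nonlocal effect. We generate the Poisson process from independent variables that create and delete points in nearby pairs.

Section 2 introduces the models, Section 3 states the main results, and Section 4 contains the general theory. Section 5 discusses open questions and Section 6 lists notation. The proofs are in Appendices A–C.

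## 2 Euclidean optimization problems and sampling models

**Definition 2.1.** For a finite set $\mathcal Y\subset\mathbb R^2$:

- $\mathsf T(\mathcal Y)$ is the length of the shortest closed polygonal path through all points of $\mathcal Y$.
- $\mathsf S(\mathcal Y)$ is the least length of a connected finite union of segments containing $\mathcal Y$.
- $\mathsf M(\mathcal Y)$ is the least total length of a perfect matching of $\mathcal Y$. If $\#\mathcal Y$ is odd, the origin is first added to $\mathcal Y$.

Throughout, $\Phi$ denotes one of $\mathsf T,\mathsf S,\mathsf M$. We have $\Phi(\varnothing)=0$ and $\Phi(t\mathcal Y)=t\Phi(\mathcal Y)$ for $t>0$.

Let $f$ be a measurable probability density on $[0,1]^2$ with
$$0<\inf f\le\sup f<\infty. \tag{2.1}$$
We write $\mathcal X_n$ for a set of $n$ i.i.d. points with density $f$. For real $n\ge1$, we write $\mathcal P_n$ for a Poisson process with intensity $nf$, and $N_n=\#\mathcal P_n$. The constant in the law of large numbers is
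$$\beta=\beta(\Phi):=\lim_{n\to\infty}\frac{\mathbb E\Phi(\mathcal P_n)}{\sqrt n}\qquad\text{for } f\equiv1 .$$

## 3 Main results: Gaussian limits and rates

### 3.1 Probability metric

For random vectors $\mathbf U,\mathbf V$ in $\mathbb R^q$ we use the Wasserstein distance
$$\mathsf d_W(\mathbf U,\mathbf V)=\sup_h|\mathbb Eh(\mathbf U)-\mathbb Eh(\mathbf V)|,$$
where $h$ ranges over the 1-Lipschitz functions. We write $\mathcal N_\Sigma$ for a centered Gaussian vector with covariance $\Sigma$, and $\mathcal N$ for a standard normal variable.

### 3.2 Gaussian approximation for tours, trees and matchings

**Theorem 3.1 (i.i.d. samples).** *For each $\Phi\in\{\mathsf T,\mathsf S,\mathsf M\}$ there is a constant $\sigma=\sigma(\Phi)>\beta/2$ with the following property. For every density satisfying (2.1), as $n\to\infty$,*
$$\operatorname{Var}\Phi(\mathcal X_n)\longrightarrow\tau_f^2:=\sigma^2-\frac{\beta^2}{4}\Big(\int\sqrt f\Big)^2>0$$
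*and*
$$\Phi(\mathcal X_n)-\mathbb E\Phi(\mathcal X_n)\ \xrightarrow{\ d\ }\ \tau_f\,\mathcal N .$$

**Theorem 3.2 (Poisson samples).** *With the same $\sigma$, and with $\kappa_f=\frac\beta2\int\sqrt f$,*
$$\Big(\Phi(\mathcal P_n)-\mathbb E\Phi(\mathcal P_n),\ \frac{N_n-n}{\sqrt n}\Big)\ \xrightarrow{\ d\ }\ \mathcal N_\Gamma,\qquad \Gamma=\begin{pmatrix}\sigma^2&\kappa_f\\ \kappa_f&1\end{pmatrix},$$
*and the covariance matrices converge to $\Gamma$. If $f\equiv1$, there is an absolute constant $C$ such that for all $n\ge3$,*
$$|\operatorname{Var}\Phi(\mathcal P_n)-\sigma^2|+\mathsf d_W\big(\Phi(\mathcal P_n)-\mathbb E\Phi(\mathcal P_n),\ \sigma\mathcal N\big)\le\frac{C}{\sqrt{\log\log n}} .$$

Both theorems are proved in Appendix B.

**Remark 3.1 (Dependence on the density).** No smoothness of $f$ is needed. The limiting Poisson variance does not depend on $f$. By the Cauchy–Schwarz inequality, the limiting i.i.d. variance is smallest for the uniform density.

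**Remark 3.2 (Centering and rate).** The theorems are centered at the exact mean, and we make no claim about its second-order asymptotics. We do not expect the rate in Theorem 3.2 to be optimal.

## 4 Region-based additive functionals and Gaussian approximation

### 4.1 Functionals of independent fields

Let $(\omega_z)_{z\in\mathbb Z^2}$ be independent random elements, not necessarily identically distributed, and write $\omega_A=(\omega_z)_{z\in A}$. A *box* of side $r\in\mathbb N$ is a translate of $\{0,\dots,r-1\}^2$ in $\mathbb Z^2$. We consider families $(F_Q)$ in which $F_Q\in L^3$ is a real function of $\omega_Q$. The index $Q$ ranges over all boxes, or over all boxes inside a given one.

### 4.2 Boundary and moment conditions

**Definition 4.1.** The family $(F_Q)$ is *region-based additive* with constant $b$ if the following hold.

**(B)** For all boxes $A\subseteq Q$, where $A$ has side $r$, there is a function $H_{A,Q}$ of $\omega_{Q\setminus A}$ such that
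$$\big\|\big(|F_Q-F_A-H_{A,Q}|-br\big)_+\big\|_3\le b\sqrt r .$$

**(M)** For every box $A$ of side one, $\|F_A\|_3\le b$.

Condition (B) concerns only the value of the functional. It allows an optimal solution to change everywhere when $\omega_A$ changes. For tours, $\omega_z$ is the set of points in the cell $z+[0,1)^2$, and $H_{A,Q}$ is the optimal length for the points in $Q\setminus A$.

### 4.3 Gaussian approximation

The first result compares the functional with a sum of independent terms.

**Theorem 4.1 (Block approximation).** *Let $(F_Q)_{Q\subseteq\Lambda}$ be region-based additive with constant $b$. Let $m\ge2$ be an integer, and let $Q_1,\dots,Q_k$ be disjoint boxes of side $m^m$ inside the box $\Lambda$. Then, for an absolute constant $C$,*
$$\operatorname{Var}\Big(F_\Lambda-\sum_{i=1}^kF_{Q_i}\Big)\le Cb^2\Big(\frac{\#\Lambda}{\log m}+\#\Big(\Lambda\setminus\bigcup_iQ_i\Big)\Big).$$

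**Theorem 4.2 (Multivariate Gaussian approximation).** *Let $(\mathbf F_Q)$ be an $\mathbb R^q$-valued family, indexed by all boxes, whose coordinates are region-based additive with constant $b$. Suppose that the law of $\mathbf F_Q$ depends only on the side of $Q$. For a box $\Lambda$ of side $L$, let $\overline{\mathbf F}_L=(\mathbf F_\Lambda-\mathbb E\mathbf F_\Lambda)/L$ and $\Sigma_L=\operatorname{Cov}\overline{\mathbf F}_L$. Then $\Sigma=\lim_L\Sigma_L$ exists, and for $L\ge3$,*
$$\|\Sigma_L-\Sigma\|+\mathsf d_W\big(\overline{\mathbf F}_L,\mathcal N_\Sigma\big)\le\frac{C(b,q)}{\sqrt{\log\log L}} .$$

The theorem applies beyond Euclidean networks. The first example below is a regression estimator whose partition is optimized globally using the responses.

**Corollary 4.1.** *The conclusion of Theorem 4.2, with a possibly degenerate limit, holds for each of the following.*

(a) *The optimal value of Potts-penalized least squares, for i.i.d. responses $Y_z$ and $\gamma>0$:*
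$$F_Q=\min_{\theta\in\mathbb R^Q}\Big\{\sum_{z\in Q}(Y_z-\theta_z)^2+\gamma\,\#\{\text{edges }zz'\text{ of }Q:\theta_z\ne\theta_{z'}\}\Big\}.$$

(b) *The ground state energy, and the log-partition function at any fixed temperature, of the planar Edwards–Anderson spin glass with free boundary and i.i.d. couplings in $L^3$.*

(c) *The independence number of the random geometric graph, with any fixed radius, on a homogeneous Poisson process in a square.*

**Remark 4.1 (Role of the assumptions).** Let the $\omega_z$ be standard normal and $F_Q=|\sum_{z\in Q}\omega_z|$. Then $|F_Q-F_A-F_{Q\setminus A}|\le2F_A$, which is $O(r)$ in every $L^p$, but $F_\Lambda/L$ is half-normal. So (B) cannot be weakened to a moment bound of order $r$. In dimension $d\ge3$, the same example has error of order $r^{d/2}$, far below the surface area $r^{d-1}$. So the analogue of Theorem 4.2 is false there.

## 5 Discussion

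In the plane, a bound on boundary effects can replace stabilization as the source of Gaussian fluctuations. Three questions remain. The first is whether tours and matchings are asymptotically normal in dimension $d\ge3$; by Remark 4.1, a proof must use more than a surface-order bound. The second is whether the planar rate is polynomial in $n$. The third concerns the adaptive procedures discussed by Shi et al. (2024). Corollary 4.1(a) treats the optimal criterion of one such procedure, but our method gives no limit law for its predictions, or for those of a forest.

## 6 Notation

- $\#A$ is cardinality, $\triangle$ is symmetric difference, $x_+=\max(x,0)$, and $\|\cdot\|_p$ is the $L^p$ norm.
- $\operatorname{bd}A$ and $\operatorname{int}A$ are the boundary and interior of a square. We set $\operatorname{dist}(A,\varnothing)=0$.
- $\mathsf E_A$ integrates out $\omega_A$ and leaves all other variables fixed.
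- $c,C$ are positive constants that may change from line to line. They are absolute in Sections A.1 and A.2, may depend on $b,q$ in Section A.3, and may depend on the bounds for the intensity in Appendix B.

## Appendix A. Proofs of results in Section 4

### A.1 A superconcentration lemma

**Lemma A.1.** *Let $Q$ be a box of side $\ell=m^m$ with $m\ge2$, and let $D\in L^3$ be a function of $(\omega_z)_{z\in\mathbb Z^2}$. Suppose that for every box $A\subseteq Q$, of side $r$, there is a function $H_A$ of $\omega_{A^c}$ with*
$$\|(|D-H_A|-r)_+\|_3\le\sqrt r. \tag{A.1}$$
*Then $\|D-\mathsf E_QD\|_2^2\le C\ell^2/\log m$.*

*Proof.* For a box $A\subseteq Q$ of side $r$, put $I(A)=\|D-\mathsf E_AD\|_2^2$. By (A.1), $\|D-H_A\|_3\le2r$. Since $\mathsf E_AH_A=H_A$,
$$I(A)\le4r^2,\qquad\|D-\mathsf E_AD\|_3\le4r. \tag{A.2}$$
In particular, we may assume $\log m\ge16$.

*Step 1: choice of a scale.* For $0\le j\le m$, let $\mathcal A_j$ be the partition of $Q$ into boxes of side $m^j$, and let $I_j=\sum_{A\in\mathcal A_j}I(A)$. The Efron–Stein inequality (Lemma C.1) and (A.2) give
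$$4\ell^2\ge I_0\ge I_1\ge\dots\ge I_m=I(Q).$$
Hence some $j\in\{1,\dots,m\}$ satisfies $I_{j-1}-I_j\le4\ell^2/m$. Fix this $j$ and put $r=m^j$.

Each $A\in\mathcal A_j$ is a union of $m^2$ boxes $a\in\mathcal A_{j-1}$. Define
$$X_A=D-\mathsf E_AD,\qquad Y_a=\mathsf E_{A\setminus a}D-\mathsf E_AD,\qquad R_A=X_A-\sum_{a\subset A}Y_a .$$
Lemma C.1 gives $\|R_A\|_2^2\le\sum_{a\subset A}I(a)-I(A)$. Therefore
$$\sum_{A\in\mathcal A_j}\|R_A\|_2^2\le\frac{4\ell^2}{m}. \tag{A.3}$$

*Step 2: the linear part is nearly Gaussian.* Fix $A\in\mathcal A_j$. Given $\omega_{A^c}$, the variables $Y_a$ with $a\subset A$ are independent and centered. Let $S=r^{-1}\sum_{a\subset A}Y_a$, and let $s^2$ be its conditional variance. By Lemma C.1,
$$I(A)=r^2\,\mathbb Es^2+\|R_A\|_2^2. \tag{A.4}$$
Since $Y_a=\mathsf E_{A\setminus a}(D-\mathsf E_aD)$, (A.2) gives $\|Y_a\|_3\le4r/m$. Thus $\sum_{a\subset A}\mathbb E|Y_a/r|^3\le64/m$.

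Fix a smooth function $\phi$ with $0\le\phi(x)\le(|x|-2)_+^2$ for all $x$ and $\phi(x)=(|x|-2)^2$ for $|x|\ge3$. Its third derivative is bounded. Let $\psi(t)=\mathbb E\phi(t\mathcal N)$. Applying Lemma C.2 conditionally on $\omega_{A^c}$ and taking expectations, we get
$$\mathbb E\psi(s)\le\mathbb E\phi(S)+C/m. \tag{A.5}$$

*Step 3: the linear part is nearly bounded.* With $Z=(|D-H_A|-r)_+$ we have
$$|X_A|\le|D-H_A|+\mathsf E_A|D-H_A|\le2r+Z+\mathsf E_AZ .$$
By (A.1), $\mathbb E(|X_A|/r-2)_+^2\le4/r\le4/m$. Since $S=(X_A-R_A)/r$,
$$\mathbb E\phi(S)\le2\,\mathbb E(|X_A|/r-2)_+^2+\frac{2\|R_A\|_2^2}{r^2}\le\frac8m+\frac{2\|R_A\|_2^2}{r^2}. \tag{A.6}$$

*Step 4: conclusion.* Let $0<\delta\le1$. We have $\phi(x)\ge x^2/9$ for $|x|\ge3$. So for $t\ge\delta$,
$$\psi(t)\ge t^2\,\mathbb P(3/\delta\le\mathcal N\le4/\delta)\ge c\,t^2e^{-8/\delta^2}.$$
Consequently $t^2\le\delta^2+Ce^{8/\delta^2}\psi(t)$ for all $t\ge0$. Combining this with (A.4)–(A.6) gives
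$$I(A)\le\delta^2r^2+Ce^{8/\delta^2}\big(\|R_A\|_2^2+r^2/m\big).$$
Summing over $A\in\mathcal A_j$ and using (A.3), we obtain
$$I(Q)\le I_j\le\ell^2\big(\delta^2+Ce^{8/\delta^2}/m\big).$$
For $\delta^2=16/\log m$, the right side equals $\ell^2(16/\log m+C/\sqrt m)$. ∎

### A.2 Proof of Theorem 4.1

For a site $z\in Q$, conditions (B) and (M) give $\|F_Q-H_{\{z\},Q}\|_3\le3b$. Hence
$$\|F_Q-\mathsf E_{\{z\}}F_Q\|_3\le6b. \tag{A.7}$$

Fix $i$ and let $D=(F_\Lambda-F_{Q_i})/(2b)$. For a box $A\subseteq Q_i$, let $H_A=(H_{A,\Lambda}-H_{A,Q_i})/(2b)$. The term $F_A$ cancels in the difference
$$2b(D-H_A)=(F_\Lambda-F_A-H_{A,\Lambda})-(F_{Q_i}-F_A-H_{A,Q_i}).$$
Two applications of (B) therefore give (A.1). Put $G=F_\Lambda-\sum_iF_{Q_i}$. By Lemma A.1,
$$\|G-\mathsf E_{Q_i}G\|_2^2=4b^2\|D-\mathsf E_{Q_i}D\|_2^2\le\frac{Cb^2\,\#Q_i}{\log m}.$$
For a site $z\in\Lambda$ outside all the $Q_i$, (A.7) gives $\|G-\mathsf E_{\{z\}}G\|_2\le6b$. The theorem follows from the Efron–Stein inequality, applied to the blocks $Q_i$ and the remaining single sites. ∎

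We record two further consequences of (A.7). The Efron–Stein inequality, and the triangle inequality for the martingale that reveals one site at a time, give
$$\operatorname{Var}F_Q\le36b^2\,\#Q,\qquad\|F_Q-\mathbb EF_Q\|_3\le6b\,\#Q. \tag{A.8}$$

### A.3 Proof of Theorem 4.2

Let $\ell=m^m$ with $\ell^4\le L$, and let $k=\lfloor L/\ell\rfloor$. Place $k^2$ disjoint boxes $Q_i$ of side $\ell$ in $\Lambda$. At most $2L\ell$ sites remain. The vector
$$\mathbf S=\frac1{k\ell}\sum_i(\mathbf F_{Q_i}-\mathbb E\mathbf F_{Q_i})$$
has covariance $\Sigma_\ell$. By (A.8), all the matrices $\Sigma_L$ are bounded by $C$. Since $0\le1-k\ell/L\le\ell/L$, Theorem 4.1 gives
$$\|\overline{\mathbf F}_L-\mathbf S\|_2\le C\big((\log m)^{-1/2}+(\ell/L)^{1/2}\big).$$
The same bound then holds for $\|\Sigma_L-\Sigma_\ell\|$. As $m$ is arbitrary, $(\Sigma_L)$ is a Cauchy sequence, and its limit satisfies $\|\Sigma-\Sigma_\ell\|\le C(\log m)^{-1/2}$.

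By (A.8), the third absolute moments of the summands of $\mathbf S$ add up to at most $Ck^2\ell^6/(k\ell)^3\le C\ell^4/L$. Lemma C.2 now gives
$$\mathsf d_W(\overline{\mathbf F}_L,\mathcal N_{\Sigma_\ell})\le C\big((\log m)^{-1/2}+(\ell^4/L)^{1/3}\big). \tag{A.9}$$
Apply (A.9) with two values $m,m'$, let $L\to\infty$, and then let $m'\to\infty$. This shows that $\mathsf d_W(\mathcal N_{\Sigma_\ell},\mathcal N_\Sigma)\le C(\log m)^{-1/2}$.

For large $L$, take the largest $m$ with $m^{8m}\le L$. Then $\ell^4/L\le L^{-1/2}$ and $\log m\ge c\log\log L$, which proves the theorem. Bounded values of $L$ are covered by enlarging the constant. ∎

### A.4 Proof of Corollary 4.1

In each case let $H_{A,Q}$ be the same functional evaluated on $Q\setminus A$. The functionals are bounded on boxes of side one, so (M) holds.

In (a), the error in (B) lies in $[0,4\gamma r]$, since at most $4r$ edges leave $A$.

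In (b), let $\omega_z$ consist of the couplings on the edges going up and to the right from $z$. The error is at most a constant times the sum of the absolute values of at most $4r$ couplings. By the Marcinkiewicz–Zygmund inequality, this sum differs from its mean by $O(\sqrt r)$ in $L^3$.

In (c), identify a box with the union of its unit cells. An independent set restricts to independent sets inside and outside $A$. Conversely, two such sets can be merged after deleting the points within the connection radius of $\operatorname{bd}A$. An independent set has $O(r)$ such points. ∎

## Appendix B. Proofs of results in Section 3

We identify a site $z$ with the cell $z+[0,1)^2$, and a box with the union of its cells.

### B.1 Cutting along a square

For a finite family $e$ of segments, let $\operatorname{len}(e)$ be its total length. Let $\partial e$ be the set of points that are endpoints of an odd number of its segments. The family contains edge-disjoint paths that pair up the points of $\partial e$. Thus, for sets of even cardinality,
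$$\mathsf M(\mathcal Y)=\min\{\operatorname{len}(e):\partial e=\mathcal Y\},\qquad\mathsf M(\mathcal Y\triangle\mathcal Y')\le\mathsf M(\mathcal Y)+\mathsf M(\mathcal Y'). \tag{B.1}$$
In particular, adding or removing segments of total length $w$ changes $\mathsf M(\partial e)$ by at most $w$.

The next lemma is a form of the patching argument of Karp (1977).

**Lemma B.1.** *Let $A$ be a closed square of side $r$. Let $\mathcal Y\subset A$ and $\mathcal Y'\subset\mathbb R^2\setminus\operatorname{int}A$ be finite.*

(a) *For $\Phi\in\{\mathsf T,\mathsf S\}$,*
$$|\Phi(\mathcal Y\cup\mathcal Y')-\Phi(\mathcal Y)-\Phi(\mathcal Y')|\le16r+2\operatorname{dist}(A,\mathcal Y').$$

(b) *If both sets have even cardinality, then*
$$|\mathsf M(\mathcal Y\triangle\mathcal Y')-\mathsf M(\mathcal Y)-\mathsf M(\mathcal Y')|\le8r.$$

*Proof.* Any even subset of $\operatorname{bd}A$ can be matched at cost at most $4r$, by pairing consecutive points.

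(a) We may assume that both sets are nonempty. They are joined by a segment of length at most $\sqrt2r+\operatorname{dist}(A,\mathcal Y')$. Adding two copies of it to the two optimal networks proves the upper bound on $\Phi(\mathcal Y\cup\mathcal Y')$.

For the lower bound, cut an optimal network for $\mathcal Y\cup\mathcal Y'$ into its parts inside and outside $A$. Adding $\operatorname{bd}A$ to either part makes it connected, at cost $4r$. This settles the case of $\mathsf S$. For $\mathsf T$, all vertices of odd degree in either part lie on $\operatorname{bd}A$. Matching them, at a further cost of at most $4r$, gives a connected Eulerian graph. Hence $\mathsf T(\mathcal Y)+\mathsf T(\mathcal Y')\le\mathsf T(\mathcal Y\cup\mathcal Y')+16r$.

(b) One inequality is (B.1). For the other, cut the segments of an optimal matching of $\mathcal Y\triangle\mathcal Y'$ where they enter and leave $A$. This gives a family $e$ inside $A$ and a family $e'$ avoiding $\operatorname{int}A$, with $\partial e\triangle\partial e'=\mathcal Y\triangle\mathcal Y'$. The set $\partial e\triangle\mathcal Y=\partial e'\triangle\mathcal Y'$ is therefore an even subset of $\operatorname{bd}A$. By (B.1), $\mathsf M(\mathcal Y)\le\operatorname{len}(e)+4r$ and $\mathsf M(\mathcal Y')\le\operatorname{len}(e')+4r$. Adding these inequalities completes the proof. ∎

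### B.2 Verification of region-based additivity

**Lemma B.2.** *Let $\lambda$ be a measurable intensity with values in $[\lambda_-,\lambda_+]\subset(0,\infty)$. There are independent variables $(\omega_z)$ and a family $\mathbf F_Q=(F_Q,K_Q)$ such that:*

1. *Both coordinates are region-based additive, with a constant depending only on $\lambda_\pm$.*
2. *The vector $\mathbf F_Q$ has the law of $(\Phi(\mathcal P),\#\mathcal P)$, where $\mathcal P$ is a Poisson process on $Q$ with intensity $\lambda$. For $\Phi=\mathsf M$, a corner $o_Q$ of $Q$ takes the place of the origin in Definition 2.1, and $o_Q=0$ when $Q=[0,L)^2$.*

*Proof.* **Tours and trees.** Let $\omega_z$ be the restriction to the cell $z$ of a Poisson process $\mathcal P$ with intensity $\lambda$. Put $F_Q=\Phi(\mathcal P\cap Q)$ and $K_Q=\#(\mathcal P\cap Q)$. The counts are exactly additive. Condition (M) and the integrability of $\mathbf F_Q$ hold because $F_Q\le\operatorname{diam}(Q)K_Q$.

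For (B), take $H_{A,Q}=\Phi(\mathcal P\cap(Q\setminus A))$. By Lemma B.1(a), it suffices to show that
$$\mathbb P\big(\operatorname{dist}(A,\mathcal P\cap(Q\setminus A))>t\big)\le Ce^{-ct}. \tag{B.2}$$
This event is impossible unless $Q$ contains a point at distance more than $t$ from $A$. In that case, by convexity, at least $ct-C$ cells of $Q\setminus A$ lie entirely within distance $t$ of $A$. All of them are empty on the event, which proves (B.2).

**Matchings: construction.** Let $\mathcal Z$ be a Poisson process with intensity $2\lambda$ whose points carry independent fair bits. Let $\omega_z$ be its restriction to the cell $z$, together with the bits.

Order the cells of a box $Q$ row by row, from top to bottom. Rows with even second coordinate run from right to left, and the others from left to right. Consecutive cells then share a side. Let $o_Q$ be the bottom corner of $Q$ at which this order ends.

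List the points of $\mathcal Z\cap Q$ as $x_1,\dots,x_k$, in the order of their cells and by first coordinate within a cell. Let $\varepsilon_1,\dots,\varepsilon_k$ be their bits. Put $x_{k+1}=o_Q$ and $\varepsilon_0=0$. Define
$$e_Q=\{[x_i,x_{i+1}]:1\le i\le k,\ \varepsilon_i=1\},\qquad F_Q=\mathsf M(\partial e_Q),\qquad K_Q=\#(\partial e_Q\setminus\{o_Q\}).$$

For $i\le k$, the point $x_i$ belongs to $\partial e_Q$ exactly when $\varepsilon_{i-1}+\varepsilon_i$ is odd. Given the positions, these $k$ events are independent and have probability $1/2$. Hence $\partial e_Q\setminus\{o_Q\}$ is a Poisson process with intensity $\lambda$. Since $\partial e_Q$ has even cardinality, it contains $o_Q$ exactly when $K_Q$ is odd. This proves assertion 2. Condition (M) and integrability follow from $F_Q\le\operatorname{diam}(Q)\,\#(\mathcal Z\cap Q)$.

**Matchings: condition (B).** Let $A\subseteq Q$ have side $r$. Each row of $A$ is an interval of cells, both in the order of $Q$ and in the order of $A$. In each of these two orders, put a mark immediately before and immediately after every row of $A$. Regard the corner, $o_Q$ or $o_A$, as coming after all cells and marks. Call a segment *special* if a mark lies between its endpoints. Each of $e_Q$ and $e_A$ has at most $2r$ special segments. Let $W_Q$ and $W_A$ be their total lengths.

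The other segments of $e_Q$ form two families.

- The family $e^{\rm in}$ consists of segments joining points in one row of $A$. It is exactly the family of nonspecial segments of $e_A$.
- The family $e^{\rm out}$ consists of segments within a stretch of consecutive cells outside $A$. It is a function of $\omega_{Q\setminus A}$, and its endpoints avoid $\operatorname{int}A$.

By (B.1) and Lemma B.1(b),
$$|F_Q-F_A-\mathsf M(\partial e^{\rm out})|\le8r+W_Q+W_A. \tag{B.3}$$
Each special segment changes the number of odd-degree vertices by at most two. So $|K_Q-K_A-\#\partial e^{\rm out}|\le8r+2$, which gives (B) for the counts.

It remains to bound $W_Q$; the argument for $W_A$ is identical. A segment that skips $g$ cells has length at most $g+3$, and the skipped cells contain no point of $\mathcal Z$. Thus $W_Q\le6r+G$, where $G$ counts the cells in runs of empty cells adjacent to a mark.

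These cells split into $4r$ disjoint, possibly empty, intervals, one on each side of each mark. They are therefore determined by $4r$ nonnegative integers with sum $G$. Any $t$ given cells are all empty with probability at most $p^t$, where $p=e^{-2\lambda_-}$. Summing over the integers gives
$$\mathbb E\,p^{-G/2}\le\sum_{t_1,\dots,t_{4r}\ge0}p^{(t_1+\dots+t_{4r})/2}=(1-\sqrt p)^{-4r}.$$
By Markov's inequality, $\mathbb P(G>Cr+t)\le e^{-ct}$ for all $t\ge0$. Together with (B.3), this proves (B). ∎

### B.3 Proof of Theorem 3.2

If $\lambda$ is constant, then by translation and reflection symmetry the law of $\mathbf F_Q$ depends only on the side of $Q$. Theorem 4.2 thus provides matrices $\Sigma_\ell(\lambda)$ converging to a limit $\Sigma(\lambda)$. They are bounded for $\lambda$ in a compact subset of $(0,\infty)$.

*Step 1: the Gaussian limit.* In this step and the next, $f$ satisfies (2.1) but need not integrate to one. Put $L=\lceil\sqrt n\,\rceil$ and $\Lambda=[0,L)^2$. The dilated process $L\mathcal P_n$ has intensity $\lambda_n(y)=nL^{-2}f(y/L)$, and $nL^{-2}\in[1/4,1]$. Apply Lemma B.2 with this intensity. Then $\mathbf F_\Lambda/L$ has the law of $(\Phi(\mathcal P_n),N_n/L)$.

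Fix $\ell=m^m$ and place $\lfloor L/\ell\rfloor^2$ boxes $Q_i$ of side $\ell$ in a grid starting at the origin. Let $\mathbf S_n=L^{-1}\sum_i(\mathbf F_{Q_i}-\mathbb E\mathbf F_{Q_i})$. Theorem 4.1 gives
$$\limsup_{n\to\infty}\big\|L^{-1}(\mathbf F_\Lambda-\mathbb E\mathbf F_\Lambda)-\mathbf S_n\big\|_2\le C(\log m)^{-1/2}. \tag{B.4}$$

Let $x\in(0,1)^2$ be a Lebesgue point of $f$, and let $Q$ be the box of the grid containing $Lx$. Then $\int_Q|\lambda_n-f(x)|\to0$. Hence the total variation distance between the Poisson processes on $Q$ with intensities $\lambda_n$ and $f(x)$ tends to zero. The centered third moments of $\mathbf F_Q$ are bounded by (A.8), so $\ell^{-2}\operatorname{Cov}\mathbf F_Q\to\Sigma_\ell(f(x))$. By bounded convergence,
$$\operatorname{Cov}\mathbf S_n\longrightarrow\int\Sigma_\ell(f(x))\,dx .$$
The third absolute moments of the summands of $\mathbf S_n$ add up to $O(1/L)$. By Lemma C.2, $\mathbf S_n$ converges in law to the centered Gaussian vector with this covariance.

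Now let $m\to\infty$ in (B.4), and note that $L/\sqrt n\to1$. We find that $(\Phi(\mathcal P_n),N_n/\sqrt n)$, after centering, converges in law to a Gaussian vector with covariance $\int\Sigma(f(x))\,dx$. The covariance matrices converge as well.

*Step 2: the covariance.* Put $\sigma^2=\Sigma_{11}(1)$ and $\kappa=\Sigma_{12}(1)$. For a constant $\lambda$, the parameters $(n,f\equiv\lambda)$ and $(n\lambda,f\equiv1)$ describe the same Poisson process. Step 1 therefore gives
$$\Sigma_{11}(\lambda)=\sigma^2,\qquad\Sigma_{12}(\lambda)=\kappa\sqrt\lambda,\qquad\Sigma_{22}(\lambda)=\lambda .$$
For $f\equiv1$, differentiating the Poisson weights yields
$$\frac{d}{dn}\mathbb E\Phi(\mathcal P_n)=\frac1n\operatorname{Cov}(\Phi(\mathcal P_n),N_n)=\frac{\kappa+o(1)}{\sqrt n}.$$
Integrating, we get $\beta=2\kappa$. This identifies the limiting covariance as $\Gamma$.

*Step 3: the rate.* If $f\equiv1$, then $\lambda_n$ is a constant in $[1/4,1]$ and $\Sigma_{11}(\lambda_n)=\sigma^2$. The stated bound is Theorem 4.2 applied to the first coordinate.

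*Step 4: $\sigma>\beta/2$.* Let $\mathcal P$ be a Poisson process with unit intensity on $[0,L)^2$, and let $A$ be one of the cells. Put $g(\mathcal Y)=\mathbb E\Phi(\mathcal Y\cup(\mathcal P\setminus A))$. By Lemma B.1 and (B.2), every $\mathcal Y\subset\operatorname{int}A$ of even cardinality satisfies
$$|g(\mathcal Y)-\Phi(\mathcal Y)-\mathbb E\Phi(\mathcal P\setminus A)|\le C. \tag{B.5}$$
For an even integer $k$, consider two events on which $\mathcal P\cap A$ has exactly $k^2$ points.

- On the first, the points have mutual distances at least $1/(2k)$. The discs of radius $1/(4k)$ around them are disjoint, and each contains length at least $1/(4k)$ of any feasible network. So $\Phi(\mathcal P\cap A)\ge k/4$.
- On the second, the points lie in a fixed disc of diameter $k^{-2}$. So $\Phi(\mathcal P\cap A)\le1$.

Fix $k$ so large that, by (B.5), every value of $g$ on the first event exceeds every value on the second by at least one. Both events have positive probability, independent of $A$ and $L$, and the number of points in $A$ is the same on both. Hence, for every real $u$,
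$$\operatorname{Var}\mathbb E[\Phi(\mathcal P)-u\,\#\mathcal P\mid\mathcal P\cap A]\ge c .$$
After centering, these conditional expectations are projections onto orthogonal subspaces for different cells. Therefore $\operatorname{Var}(\Phi(\mathcal P)-u\,\#\mathcal P)\ge cL^2$. Dividing by $L^2$ and letting $L\to\infty$ gives $\sigma^2-u\beta+u^2\ge c$. The choice $u=\beta/2$ completes the proof. ∎

### B.4 Proof of Theorem 3.1

Since $\int\sqrt f\le1$ and $\sigma>\beta/2$, we have $\tau_f^2>0$. The usual de-Poissonization argument relies on stabilization of the add-one cost, which is unavailable here. Instead, in the spirit of Le Cam (1958), we let a small corner of the square absorb the constraint on the sample size.

Write $\mu_n=\mathbb E\Phi(\mathcal P_n)$. For $0<\delta\le1/2$, let
$$B=[0,\delta]^2,\qquad U(\mathcal Y)=\Phi(\mathcal Y\setminus B),\qquad V(\mathcal Y)=\Phi(\mathcal Y\cap B).$$
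Lemma B.1 gives
$$|\Phi(\mathcal Y)-U(\mathcal Y)-V(\mathcal Y)|\le16\delta+2\operatorname{dist}(B,\mathcal Y\setminus B). \tag{B.6}$$
For $\Phi=\mathsf M$ we use here that the origin lies on $\operatorname{bd}B$, so it may be added to either part.

Below, $k$ is an integer with $|k-n|\le\sqrt n$. For $\mathcal Y=\mathcal X_k$, the distance in (B.6) is bounded and tends to zero in probability, uniformly in $k$. By Theorem 3.2 and scaling, $V(\mathcal P_n)-\mathbb EV(\mathcal P_n)$ converges in law to $\delta\sigma\mathcal N$, and its variance converges to $\delta^2\sigma^2$.

Let $E$ be $B$ or its complement, and put $p_E=\int_Ef$. The law of $\mathcal X_k\cap E$ has a density with respect to the law of $\mathcal P_n\cap E$. At a configuration with $j$ points, this density equals
$$\frac{\mathbb P(\operatorname{Poi}(n(1-p_E))=k-j)}{\mathbb P(\operatorname{Poi}(n)=k)}\le\frac{C}{\sqrt{1-p_E}}, \tag{B.7}$$
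where the bound holds for large $n$ by Lemma C.3.

*Step 1: nearby sample sizes give nearby laws.* For $E=B$, the bound (B.7) is uniform in $\delta$. Hence $\mathbb E|V(\mathcal X_k)-\mathbb EV(\mathcal P_n)|\le C\delta+o(1)$, and (B.6) gives
$$\mathbb E\big|\Phi(\mathcal X_k)-U(\mathcal X_k)-\mathbb EV(\mathcal P_n)\big|\le C\delta+o(1), \tag{B.8}$$
uniformly in $k$.

The set $\mathcal X_k\setminus B$ consists of a $\operatorname{Bin}(k,1-p_B)$ number of i.i.d. points, and $p_B(1-p_B)\ge c\delta^2$. By Lemma C.3, the total variation distance between $\mathcal X_k\setminus B$ and $\mathcal X_n\setminus B$ is at most $C|k-n|/(\delta\sqrt n)$.

Let $h$ be 1-Lipschitz with $|h|\le1$. Fix $0<\theta\le1/4$ and take $\delta=\sqrt\theta$. Combining the total variation bound with (B.8) for $k$ and for $n$, we obtain
$$\sup_{|k-n|\le\theta\sqrt n}\big|\mathbb Eh(\Phi(\mathcal X_k)-\mu_n)-\mathbb Eh(\Phi(\mathcal X_n)-\mu_n)\big|\le C\sqrt\theta+o(1). \tag{B.9}$$

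*Step 2: conditioning.* Let $(G,G')$ be the Gaussian limit in Theorem 3.2. Average (B.9) over $k$, using the law of $N_n$ conditioned on $|N_n-n|\le\theta\sqrt n$. Theorem 3.2 gives
$$\limsup_{n\to\infty}\Big|\mathbb Eh(\Phi(\mathcal X_n)-\mu_n)-\mathbb E\big[h(G)\,\big|\,|G'|\le\theta\big]\Big|\le C\sqrt\theta .$$
We can write $G=\kappa_fG'+\tau_f\mathcal N$ with $\mathcal N$ independent of $G'$. Letting $\theta\to0$ shows that $\Phi(\mathcal X_n)-\mu_n$ converges in law to $\tau_f\mathcal N$.

*Step 3: moments.* Take $\delta=1/2$. The centered variables $\Phi(\mathcal P_n)$ and $V(\mathcal P_n)$ converge in law together with their variances, so their squares are uniformly integrable. The right side of (B.6) is bounded, so the same holds for the centered $U(\mathcal P_n)$.

Both densities in (B.7) are now bounded. Hence the squares of $U(\mathcal X_n)-\mathbb EU(\mathcal P_n)$ and of $V(\mathcal X_n)-\mathbb EV(\mathcal P_n)$ are uniformly integrable. By (B.6), so is $(\Phi(\mathcal X_n)-\mu_n)^2$. It follows that $\mathbb E\Phi(\mathcal X_n)-\mu_n\to0$ and $\operatorname{Var}\Phi(\mathcal X_n)\to\tau_f^2$. ∎

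## Appendix C. Auxiliary results

**Lemma C.1 (Efron and Stein, 1981).** *Let $G\in L^2$ be a function of independent variables $\xi_0,\xi_1,\dots,\xi_k$, and let $\mathsf E_i$ integrate out $\xi_i$. For $1\le i\le k$, put*
$$X=G-\mathbb E[G\mid\xi_0],\qquad Y_i=\mathbb E[X\mid\xi_0,\xi_i],\qquad R=X-\sum_{i=1}^kY_i .$$
*Then*
$$\|X\|_2^2=\sum_{i=1}^k\|Y_i\|_2^2+\|R\|_2^2,\qquad\|X\|_2^2+\|R\|_2^2\le\sum_{i=1}^k\|G-\mathsf E_iG\|_2^2 .$$

*Proof.* For $J\subseteq\{1,\dots,k\}$, let $G_J=\prod_{i\in J}(1-\mathsf E_i)\prod_{i\notin J}\mathsf E_i\,G$, with both products over $1\le i\le k$. These variables are orthogonal. We have $X=\sum_{J\ne\varnothing}G_J$, $Y_i=G_{\{i\}}$ and $G-\mathsf E_iG=\sum_{J\ni i}G_J$. The identity follows. The right side of the inequality equals $\sum_J\#J\,\|G_J\|_2^2$, which proves it. ∎

**Lemma C.2 (Lindeberg).** *Let $\mathbf S$ be a sum of independent centered vectors $\mathbf Y_i$ in $\mathbb R^q$, with $\operatorname{Cov}\mathbf S=\Sigma$ and $\rho=\sum_i\mathbb E|\mathbf Y_i|^3$. If the third partial derivatives of $\phi\in C^3$ are bounded by $M$, then*
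$$|\mathbb E\phi(\mathbf S)-\mathbb E\phi(\mathcal N_\Sigma)|\le C_qM\rho .$$
*Moreover, $\mathsf d_W(\mathbf S,\mathcal N_\Sigma)\le C_q\rho^{1/3}$.*

*Proof.* Replace the summands one at a time by Gaussian vectors with the same covariances, and use Taylor's formula. For the second bound, convolve a 1-Lipschitz function with a Gaussian density of scale $t$. This changes the function by at most $C_qt$ and bounds its third derivatives by $C_q/t^2$. Take $t=\rho^{1/3}$. ∎

**Lemma C.3.** *The following hold with absolute constants.*

1. *$\max_j\mathbb P(\operatorname{Poi}(t)=j)\le C/\sqrt t$ for all $t>0$.*
2. *$\mathbb P(\operatorname{Poi}(n)=k)\ge c/\sqrt n$ for $n\ge4$ and integers $k$ with $|k-n|\le\sqrt n$.*
3. *For $k\ge n/2$, the total variation distance between $\operatorname{Bin}(k,p)$ and $\operatorname{Bin}(n,p)$ is at most $C|k-n|/\sqrt{np(1-p)}$.*

*Proof.* The first two statements follow from Stirling's formula. By unimodality, the total variation distance between $\operatorname{Bin}(j,p)$ and its shift by one equals its largest atom, which is at most $C/\sqrt{jp(1-p)}$. Since $\operatorname{Bin}(j+1,p)$ is a mixture of these two laws, summing over $j$ gives the third statement. ∎

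## References

Aizenman, M. and Wehr, J. (1990). Rounding effects of quenched randomness on first-order phase transitions. *Comm. Math. Phys.* 130.

Beardwood, J., Halton, J. H. and Hammersley, J. M. (1959). The shortest path through many points. *Proc. Cambridge Philos. Soc.* 55.

Bhattacharjee, C. and Molchanov, I. (2022). Gaussian approximation for sums of region-stabilizing scores. *Electron. J. Probab.* 27.

Chatterjee, S. (2018). On the decay of correlations in the random field Ising model. *Comm. Math. Phys.* 362.

Chatterjee, S. (2019a). A general method for lower bounds on fluctuations of random variables. *Ann. Probab.* 47.

Chatterjee, S. (2019b). Central limit theorem for the free energy of the random field Ising model. *J. Stat. Phys.* 175.

Chatterjee, S. and Sen, S. (2017). Minimal spanning trees and Stein's method. *Ann. Appl. Probab.* 27.

Dario, P., Harel, M. and Peled, R. (2024). Quantitative disorder effects in low-dimensional spin systems. *Comm. Math. Phys.* 405.

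Efron, B. and Stein, C. (1981). The jackknife estimate of variance. *Ann. Statist.* 9.

Imry, Y. and Ma, S.-K. (1975). Random-field instability of the ordered state of continuous symmetry. *Phys. Rev. Lett.* 35.

Karp, R. M. (1977). Probabilistic analysis of partitioning algorithms for the traveling-salesman problem in the plane. *Math. Oper. Res.* 2.

Kesten, H. and Lee, S. (1996). The central limit theorem for weighted minimal spanning trees on random points. *Ann. Appl. Probab.* 6.

Lachièze-Rey, R., Peccati, G. and Yang, X. (2022). Quantitative two-scale stabilization on the Poisson space. *Ann. Appl. Probab.* 32.

Last, G., Peccati, G. and Schulte, M. (2016). Normal approximation on Poisson spaces: Mehler's formula, second order Poincaré inequalities and stabilization. *Probab. Theory Related Fields* 165.

Le Cam, L. (1958). Un théorème sur la division d'un intervalle par des points pris au hasard. *Publ. Inst. Statist. Univ. Paris* 7.

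Papadimitriou, C. H. (1978). The probabilistic analysis of matching heuristics. *Proc. 15th Allerton Conference on Communication, Control and Computing.*

Penrose, M. D. and Yukich, J. E. (2001). Central limit theorems for some graphs in computational geometry. *Ann. Appl. Probab.* 11.

Redmond, C. and Yukich, J. E. (1994). Limit theorems and rates of convergence for Euclidean functionals. *Ann. Appl. Probab.* 4.

Rhee, W. T. (1991). On the fluctuations of the stochastic traveling salesperson problem. *Math. Oper. Res.* 16.

Rhee, W. T. and Talagrand, M. (1989). A sharp deviation inequality for the stochastic traveling salesman problem. *Ann. Probab.* 17.

Shi, Z., Bhattacharjee, C., Balasubramanian, K. and Polonik, W. (2024). Multivariate Gaussian approximation for random forest via region-based stabilization. arXiv:2403.09960.

Steele, J. M. (1981a). Subadditive Euclidean functionals and nonlinear growth in geometric probability. *Ann. Probab.* 9.

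Steele, J. M. (1981b). Complete convergence of short paths and Karp's algorithm for the TSP. *Math. Oper. Res.* 6.

Steele, J. M. (1997). *Probability Theory and Combinatorial Optimization.* SIAM.

Talagrand, M. (1995). Concentration of measure and isoperimetric inequalities in product spaces. *Publ. Math. IHÉS* 81.

Trauthwein, T. (2022). Quantitative CLTs on the Poisson space via Skorohod estimates and $p$-Poincaré inequalities. arXiv:2212.03782.

Yukich, J. E. (1998). *Probability Theory of Classical Euclidean Optimization Problems.* Lecture Notes in Mathematics 1675, Springer.
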